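\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsthm,hyperref}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Hsc}{\mathbf{H}^{\mathrm{sc}}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\AAA}{\mathbf{A}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\Asc}{\mathcal{A}^{\mathrm{sc}}_e}
\newcommand{\gl}{\mathfrak{g}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
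\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Poincar\'e series and cuspidal functions]{Poincar\'e series and cuspidal functions in the Hall algebra of a quiver or a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a semistable graded module over the preprojective algebra of a quiver we attach a Poincar\'e series in the Hall algebra over a finite field. Once the gradings are normalized, these series form an orthogonal basis of the space of functions whose constant terms vanish in all destabilizing directions, and their ordered products form an orthogonal basis of the whole Hall algebra. This holds for every quiver and every dimension vector. For generic stability, the index set is the set of rational points of the $\Gm$-fixed locus of a Nakajima quiver variety. Cuspidal functions are the kernel of explicit linear forms in this basis, which extends Hennecart's description from affine quivers to all quivers. The method also applies to automorphic forms for $\GL_n$ over a function field, in arbitrary level. For generic tame ramification, it gives an orthogonal basis of the space of cusp forms indexed by stable graded parabolic Higgs bundles.
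\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Hall algebra $\HH=\HH_{Q,\F_q}$ of a quiver $Q$ is generated by its primitive elements, called \emph{cuspidal functions}. Sevenhant and Van den Bergh \cite{SV} used them to identify $\HH$ with the positive part of a quantum Borcherds algebra. The number of these generators is now well understood. Bozec and Schiffmann \cite{BS} showed that it is a polynomial in $q$, and Davison, Hennecart and Schlegel Mejia \cite{DHS} expressed this polynomial through the intersection cohomology of quiver varieties.

Much less is known about the functions themselves. Hennecart \cite{He} determined them for affine quivers, and thereby in the isotropic dimensions of any quiver. Deng and Li \cite{DL} extended his result to tame hereditary algebras. The description has two steps: regular representations provide a larger space with a natural basis, and cuspidal functions are then cut out of it by a linear form. Both steps rest on the classification of representations, which is not available for a wild quiver. The problem posed in \cite{He}, to find natural generators of $\HH$, was left open in that case.

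We carry out both steps for all quivers and all dimension vectors. The role of regular representations is played by semistable graded modules over the preprojective algebra, and no classification is needed. The same argument works for automorphic forms over a function field, the setting from which cuspidal functions take their name.

The paper is organized as follows. Section \ref{s2} introduces graded modules and their stability. In Section \ref{s3} we define Poincar\'e series and compute their scalar products. Section \ref{s4} proves that they form a basis, and Section \ref{s5} describes cuspidal functions. Section \ref{s6} treats curves.

\subsection{The main results}

\subsubsection{An orthogonal basis of Poincar\'e series}
Let $Q$ be a finite quiver, possibly with loops and oriented cycles. Fix a slope function $\mu$ on dimension vectors and a nontrivial character $\psi$ of $(\F_q,+)$. We call $f\in\HH[\dd]$ \emph{semicuspidal} if the component of $\Delta(f)$ in $\HH[\dd-\ee]\otimes\HH[\ee]$ vanishes whenever $\mu(\ee)>\mu(\dd)$. Such functions form a space $\Hsc[\dd]$, which contains the cuspidal functions of dimension $\dd$.

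A graded module $B$ over the preprojective algebra $\Pi$ is a sequence $B_0,B_1,\dots$ of representations of $Q$, almost all zero, with linear forms $\xi_k$ on $\Ext^1(B_k,B_{k+1})$. Its \emph{Poincar\'e series} is the function
\begin{equation}\label{intrinsic}
\Gamma_B(M)=\sum_{(F,\iota)}\psi\Big(\sum_k\xi_k(\eta_k)\Big).
\end{equation}
The sum is over filtrations $M=F^0\supseteq F^1\supseteq\cdots$ by subrepresentations together with isomorphisms $\iota_k:F^k/F^{k+1}\to B_k$, and $\eta_k\in\Ext^1(B_k,B_{k+1})$ is the class of $F^k/F^{k+2}$. We call $B$ \emph{minimal} if it is semistable and its grading is normalized as in Definition \ref{minimal}. Below, $(-,-)$ is Green's scalar product and $\langle-,-\rangle$ is the Euler form.

\begin{theorem}\label{thmA}
\begin{enumerate}
\item For every $\dd\neq0$, the functions $\Gamma_B$, where $B$ runs over the isomorphism classes of minimal graded $\Pi$-modules of dimension $\dd$, form an orthogonal basis of $\Hsc[\dd]$. Moreover
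\[
(\Gamma_B,\Gamma_B)=|\Aut B|\;q^{-\sum_{k<l}\langle B_k,B_l\rangle}.
\]
\item The products $\Gamma_{B^1}\star\dots\star\Gamma_{B^r}$, with $r\geq0$, all $B^j$ minimal and $\mu(B^1)<\dots<\mu(B^r)$, form an orthogonal basis of $\HH$.
\end{enumerate}
\end{theorem}

These generators take integer values, do not depend on $\psi$, and are permuted by the linear autoequivalences that preserve dimension vectors. If $\mu$ is generic for $\dd$, the basis in (1) is indexed by the $\F_q$-points of the $\Gm$-fixed locus of a Nakajima quiver variety. That locus is smooth, and it is projective when $Q$ is acyclic.

\subsubsection{Cuspidal functions as the kernel of explicit linear forms}
Given graded modules $B'$ and $B''$, let $B'\boxplus B''$ be their direct sum after $B''$ has been shifted to degrees above those of $B'$.

\begin{theorem}\label{thmB}
The cuspidal functions of dimension $\dd$ are exactly the sums $\sum_Bc_B\Gamma_B$, over minimal $B$ of dimension $\dd$, such that
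\[
\sum_Bc_B\,(\Gamma_B,\Gamma_{B'\boxplus B''})=0
\]
for all minimal $B',B''$ with $\dim B'+\dim B''=\dd$ and $\mu(B'')\leq\mu(\dd)$. The coefficients $(\Gamma_B,\Gamma_{B'\boxplus B''})$ are given by the closed formula \eqref{petersson}, a sum over flags of graded submodules.
\end{theorem}

For an affine quiver and the slope given by the defect, $\Hsc[r\delta]$ is the degree $r\delta$ part of the regular Hall algebra of \cite{He}. The equations above are not independent in general, and we do not extract a basis of their kernel. No such basis can be natural, already for the Kronecker quiver (Proposition \ref{nobasis}).

\subsubsection{Cusp forms on a curve}
Let $X$ be a smooth projective geometrically connected curve over $\F_q$, with function field $\KK$, ad\`eles $\AAA$ and integral ad\`eles $\OO$. Let $\Asc$ be the space of compactly supported, locally constant, semicuspidal functions on the degree $e$ part of $\GL_n(\KK)\backslash\GL_n(\AAA)$. It contains the cusp forms of degree $e$ and of every level. A graded Higgs bundle $B$ with arbitrary poles determines a closed subgroup $H_B$ of $\GL_n(\OO)$ and a character $\psi_B$ of $H_B$ (Section \ref{s61}).

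\begin{theorem}\label{thmC}
Poincar\'e series define an isomorphism of representations of $\GL_n(\OO)$,
\[
\bigoplus_B\Ind_{H_B}^{\GL_n(\OO)}\psi_B\xrightarrow{\ \sim\ }\Asc,
\]
where $B$ runs over the minimal graded Higgs bundles of rank $n$ and degree $e$. The images of the summands are pairwise orthogonal, and on each summand the map is an isometry up to an explicit constant.
\end{theorem}

For many types of ramification, tame or wild, every function is cuspidal, and the theorem decomposes the space of cusp forms itself (Corollary \ref{types}). For generic split tame ramification and $\gcd(n,e)=1$, we obtain an orthogonal basis of cusp forms indexed by the $\Gm$-fixed $\F_q$-points of the moduli space of parabolic Higgs bundles (Corollary \ref{tame}).

In the regular semisimple case, Yu \cite[Theorem 1.4]{Yu}, building on work of Arinkin (see \cite{De}) and Lin, proved that these points are as numerous as the Frobenius-invariant $\ell$-adic local systems with the corresponding monodromy. He asked whether there is a natural bijection. We do not give one. We show instead that the space spanned by the corresponding Hecke eigenforms has a second natural basis, indexed by the Higgs bundles.

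\subsection{Sources of the method}
The series $\Gamma_B$ are modelled on Kawanaka's generalized Gelfand--Graev characters \cite{Ka} and on degenerate Whittaker coefficients \cite{GGS}. Semicuspidality is the condition behind Arthur's truncation \cite{Ar} and the slope subalgebras of shuffle algebras \cite{Ne}. The change of filtration in Lemma \ref{exchange} is Simpson's destabilizing modification \cite[\S3]{Si}, and its effect on Fourier coefficients is a form of the root exchange of \cite{GRS}. Simpson proved that a filtration with stable associated graded is unique up to shift \cite[\S4]{Si}, and Langer made a canonical choice in the semistable case \cite{La}. Our point is that Simpson's existence and uniqueness statements become, for functions over a finite field, the completeness and the orthogonality of Poincar\'e series. For instability stratifications of cotangent stacks in the setting of $D$-modules, see \cite{MN}.

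\section{Graded modules over the preprojective algebra}\label{s2}

\subsection{Notation}
Let $Q=(I,\Omega)$. In Sections \ref{s2} to \ref{s5}, vector spaces are finite dimensional over $\F_q$ and $I$-graded, and so are their subspaces. Write $\Hom_I$ for $I$-graded linear maps, and put
\[
E(V,W)=\bigoplus_{a:i\to j}\Hom(V_i,W_j),\qquad \langle V,W\rangle=\dim\Hom_I(V,W)-\dim E(V,W).
\]
The group $G_V=\prod_i\GL(V_i)$ acts on $E_V=E(V,V)$ by conjugation. The dual of $E_V$ is $E_V^*=\bigoplus_{a:i\to j}\Hom(V_j,V_i)$, through the pairing $\tr(\xi x)=\sum_a\tr(\xi_ax_a)$.

A \emph{filtration} $F$ of $V$ is a decreasing sequence of subspaces with $F^k=V$ for $k\leq0$ and $F^k=0$ for $k\gg0$. We put
\[
E_F^m=\{y\in E_V: yF^k\subseteq F^{k+m}\text{ for all }k\},
\]
and we let $U_F\subseteq G_V$ be the group of elements that preserve $F$ and act trivially on $\gr_FV$.

A \emph{graded representation} is a space $B=\bigoplus_{k\geq0}B_k$ with elements $x\in E_B$ of degree $0$ and $\xi\in E_B^*$ of degree $-1$. It carries the filtration $F^k=\bigoplus_{l\geq k}B_l$. It is a \emph{graded $\Pi$-module} if $\sum_a[x_a,\xi_a]=0$, that is, if $\tr(\xi[u,x])=0$ for all $u\in\Hom_I(B,B)$. A \emph{graded submodule} is a graded subspace stable under $x$ and $\xi$. The shift $B[s]$ is defined by $B[s]_k=B_{k-s}$.

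Each $B_k$ is a representation of $Q$, and $\Ext^1(B_k,B_{k+1})$ is the cokernel of the map
\[
\Hom_I(B_k,B_{k+1})\to E(B_k,B_{k+1}),\qquad u\mapsto[u,x].
\]
So, for a $\Pi$-module, $\xi$ is a family of linear forms $\xi_k$ as in the introduction. Subrepresentations $N_k\subseteq B_k$ form a graded submodule if and only if each $\xi_k$ vanishes on the image of $\Ext^1(B_k/N_k,N_{k+1})$.

\subsection{Stability}
Fix a linear form $\sigma:\Z^I\to\Z$. Put $|\ee|=\sum_i\ee_i$ and $\mu(\ee)=\sigma(\ee)/|\ee|$. When a dimension vector $\dd$ is given, we use the linear form
\[
\theta(\ee)=|\dd|\,\sigma(\ee)-\sigma(\dd)\,|\ee|=|\dd|\,|\ee|\,(\mu(\ee)-\mu(\dd)).
\]
It vanishes on $\dd$. We write $\theta(N)$ for $\theta(\dim N)$.

\begin{definition}\label{minimal}
A nonzero graded $\Pi$-module $B$ of dimension $\dd$ is \emph{semistable} if $\theta(N)\leq0$ for every graded submodule $N$. It is \emph{minimal} if, in addition, $\theta(N)<0$ for every graded submodule $N\neq B$ with $N_0=B_0$.
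\end{definition}

Taking $N=0$ shows that a minimal module has $B_0\neq0$. A module concentrated in degree $0$ is minimal if and only if it is a semistable representation of $Q$.

\begin{remark}\label{generic}
Call $\mu$ \emph{generic} for $\dd$ if $\theta(\ee)\neq0$ for all $0<\ee<\dd$. Then minimal means stable with $B_0\neq0$. The stable $\Pi$-modules of dimension $\dd$ have a smooth fine moduli space $\mathfrak{M}$, a Nakajima quiver variety \cite{Ki,CBV}, on which $\Gm$ acts by scaling $\xi$. We recall the standard description of the fixed points.

A fixed point determines a cocharacter of $G_V/\Gm$, hence a grading that is unique up to shift. Conversely, a semistable graded module is semistable as an ungraded module, because its maximal destabilizing submodule is $\Gm$-invariant. So the minimal modules are the $\F_q$-points of $\mathfrak{M}^{\Gm}$. If $Q$ is acyclic, $\Gm$ contracts the affine quotient to a point, so $\mathfrak{M}^{\Gm}$ is projective.
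\end{remark}

\section{Poincar\'e series in the Hall algebra of a quiver}\label{s3}

\subsection{Recollections on the Hall algebra}
If $\dim V=\dd$, then $\HH[\dd]$ is the space of $G_V$-invariant complex functions on $E_V$. With $\nu=q^{1/2}$, the product and the scalar product are
\[
(f\star g)(M)=\sum_{N\subseteq M}\nu^{\langle M/N,N\rangle}f(M/N)g(N),\qquad (f,g)=\frac1{|G_V|}\sum_{y\in E_V}f(y)\overline{g(y)}.
\]
The coproduct $\Delta$ is the adjoint of $\star$. By Green's theorem \cite{Gr}, it is an algebra morphism when $\HH\otimes\HH$ has the product
\[
(f\otimes g)(f'\otimes g')=\nu^{\langle g,f'\rangle+\langle f',g\rangle}(f\star f')\otimes(g\star g').
\]
A function $f\in\HH[\dd]$ is cuspidal if and only if it is orthogonal to $\HH[\dd-\ee]\star\HH[\ee]$ for all $0<\ee<\dd$. Likewise, by the definition of $\Hsc$,
\begin{equation}\label{split}
\HH[\dd]=\Hsc[\dd]\oplus\sum_{\mu(\ee)>\mu(\dd)}\HH[\dd-\ee]\star\HH[\ee],
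\end{equation}
and the two summands are orthogonal.

\subsection{Definition of the Poincar\'e series}
Let $B$ be a graded representation with filtration $F$, and let $U=U_F$. Define a function $\phi_B$ on $E_B$ by $\phi_B(y)=\psi(\tr\xi y)$ if $y\in x+E_F^1$, and $\phi_B(y)=0$ otherwise. Put
\begin{equation}\label{defGamma}
\Gamma_B(y)=\frac1{|U|}\sum_{g\in G_B}\phi_B(gyg^{-1}).
\end{equation}
Let $u\in U$ have degree one part $u_1$. For $y\in x+E_F^1$ we have $uyu^{-1}\equiv y+[u_1,x]$ modulo $E_F^2$. Hence $u$ multiplies $\phi_B$ by $\psi(\tr\xi[u_1,x])$. It follows that $\Gamma_B=0$ unless $B$ is a $\Pi$-module. If $B$ is a $\Pi$-module, then $\phi_B$ is $U$-invariant and \eqref{defGamma} is \eqref{intrinsic}.

For $f\in\HH[\dd]$, the scalar product with $\Gamma_B$ is a Fourier coefficient:
\begin{equation}\label{coeff}
(f,\Gamma_B)=\frac1{|U|}\sum_{y\in x+E_F^1}f(y)\,\overline{\psi(\tr\xi y)}.
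\end{equation}
From \eqref{intrinsic} we see that $\Gamma_B=|\Aut B|\,[B]$ if $B$ is concentrated in degree $0$, that $\Gamma_{B[s]}=\Gamma_B$, and that
\begin{equation}\label{product}
\Gamma_{B'}\star\Gamma_{B''}=\nu^{\langle B',B''\rangle}\,\Gamma_{B'\boxplus B''}.
\end{equation}
Apply \eqref{coeff} and \eqref{product} with $B'$ and $B''$ in degree $0$. We find that $f$ is semicuspidal if and only if
\begin{equation}\label{constant}
\sum_{z\in E(V/W,W)}f(y+z)=0\qquad\text{whenever $y\in E_V$ preserves $W\subseteq V$ and $\theta(W)>0$.}
\end{equation}

\begin{remark}
For $t\in\F_q^\times$, the modules $(x,\xi)$ and $(x,t\xi)$ are isomorphic through the grading. So $\Gamma_B$ does not depend on $\psi$. Its values are therefore Galois invariant algebraic integers, that is, integers. Formula \eqref{intrinsic} and Definition \ref{minimal} involve only dimension vectors and the linear category of representations of $Q$. This gives the naturality stated in the introduction.
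\end{remark}

\subsection{The scalar product of two Poincar\'e series}
Let $B=(x,\xi)$ and $B'=(x',\xi')$ be graded $\Pi$-modules of the same dimension.

\begin{definition}
A \emph{matching} between $B$ and $B'$ consists of finite decreasing filtrations $(N^m)_{m\in\Z}$ of $B$ and $(N'^m)_{m\in\Z}$ of $B'$ by graded submodules, and of isomorphisms of $\Pi$-modules
\[
\gamma_m:N^m/N^{m+1}\longrightarrow N'^{-m}/N'^{-m+1}
\]
such that $\gamma_m$ raises degrees by $m$.
\end{definition}

Given a matching, let $A_{k,l}$ be the degree $k$ part of $N^{l-k}/N^{l-k+1}$. Split both filtrations as graded vector spaces. The $\gamma_m$ then identify both $B$ and $B'$ with $\bigoplus_{k,l\geq0}A_{k,l}$, graded by $k$ for $B$ and by $l$ for $B'$. Under this identification,
\begin{equation}\label{Nm}
N^m=\bigoplus_{l-k\geq m}A_{k,l},\qquad N'^m=\bigoplus_{k-l\geq m}A_{k,l}.
\end{equation}

\begin{proposition}\label{pairing}
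We have
\begin{equation}\label{petersson}
(\Gamma_B,\Gamma_{B'})=\sum_{\text{matchings}}q^{-\sum_{k<k',\,l<l'}\langle A_{k,l},A_{k',l'}\rangle}\;\psi\big(\tr(\xi x'-\xi'x)\big),
\end{equation}
and each term is independent of the splittings.
\end{proposition}

\begin{proof}
Let $F,U$ and $F',U'$ be the filtrations and unipotent groups of $B$ and $B'$. By \eqref{defGamma},
\[
(\Gamma_B,\Gamma_{B'})=\frac1{|U||U'|}\sum_g\sum_{y\in E_B}\phi_B(y)\,\overline{\phi_{B'}(g^{-1}yg)},
\]
where $g$ runs over the $I$-graded linear isomorphisms $B'\to B$. The inner sum depends only on the double coset $UgU'$.

Given $g$, let $N_k^m$ be the image of $F^k\cap gF'^{k+m}$ in $B_k$, and define $N'^m$ symmetrically. The Zassenhaus lemma provides linear isomorphisms $\gamma_m$. By the Bruhat decomposition, this is a bijection between the double cosets and the data of a matching with all conditions involving $x,\xi,x',\xi'$ dropped. Any choice of splittings gives a representative of the double coset. Fix one, and use it to identify $B$ and $B'$ with $\bigoplus A_{k,l}$. The double coset has $|U||U'|/|U\cap U'|$ elements, so it contributes
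\[
\frac1{|U\cap U'|}\sum_{y\in(x+E_F^1)\cap(x'+E^1_{F'})}\psi\big(\tr(\xi-\xi')y\big).
\]

Decompose all maps by bidegree. The components of $x$, $\xi$, $x'$, $\xi'$ have bidegrees of the form $(0,*)$, $(-1,*)$, $(*,0)$, $(*,-1)$ respectively. The two cosets meet if and only if:
\begin{enumerate}
\item[(a)] $x$ has no component of bidegree $(0,<0)$, $x'$ has none of bidegree $(<0,0)$, and $x$ and $x'$ have the same component $x_{00}$ of bidegree $(0,0)$.
\end{enumerate}
In that case the intersection is $x+x'-x_{00}+(E_F^1\cap E^1_{F'})$. The sum is then nonzero if and only if $\xi-\xi'$ vanishes on $E^1_F\cap E^1_{F'}$, which means:
\begin{enumerate}
\item[(b)] $\xi$ has no component of bidegree $(-1,<-1)$, $\xi'$ has none of bidegree $(<-1,-1)$, and $\xi$ and $\xi'$ have the same component of bidegree $(-1,-1)$.
\end{enumerate}
By \eqref{Nm}, conditions (a) and (b) together say that $N^m$ and $N'^m$ are submodules and that the $\gamma_m$ are $\Pi$-linear. When they hold, every term of the sum equals $\psi(\tr(\xi x'-\xi'x))$. Finally, $|E_F^1\cap E_{F'}^1|/|U\cap U'|$ is the power of $q$ in \eqref{petersson}.
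\end{proof}

\section{Semicuspidal functions of a quiver}\label{s4}

\subsection{Orthogonality}

\begin{proposition}\label{orth}
Let $B$ and $B'$ be minimal of dimension $\dd$. Then $\Gamma_B$ is semicuspidal, and
\[
(\Gamma_B,\Gamma_{B'})=|\mathrm{Isom}(B,B')|\;q^{-\sum_{k<l}\langle B_k,B_l\rangle}.
\]
\end{proposition}

\begin{proof}
Let $M'$ and $M''$ be representations of $Q$ whose dimensions add up to $\dd$, and let $s$ exceed all degrees of $B$. The product $[M']\star[M'']$ is a multiple of $\Gamma_{M'\oplus M''[s]}$. In any matching between $B$ and $M'\oplus M''[s]$, the submodule $N^1=\bigoplus_kA_{k,s}$ of $B$ has the dimension of $M''$. If $\theta(M'')>0$, there is therefore no matching, and $(\Gamma_B,[M']\star[M''])=0$. So $\Gamma_B$ is semicuspidal.

Now consider a matching between $B$ and $B'$. By \eqref{Nm}, $\dim N^0+\dim N'^1=\dd$, so $\theta(N^0)+\theta(N'^1)=0$. Both terms are nonpositive, hence $\theta(N^0)=0$. Also $N^0_0=B_0$, because $A_{0,l}=0$ for $l<0$. Minimality gives $N^0=B$, that is, $A_{k,l}=0$ for $l<k$. By symmetry, $A_{k,l}=0$ for $k<l$. The matching is thus just an isomorphism $B\to B'$ of graded modules. Its phase in \eqref{petersson} is $1$ for degree reasons.
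\end{proof}

\subsection{Completeness}

\begin{lemma}\label{exchange}
Let $f\in\HH[\dd]$ satisfy $(f,\Gamma_B)\neq0$, and let $N$ be a graded submodule of $B$. Then there is a graded $\Pi$-module $\widetilde B$ such that $(f,\Gamma_{\widetilde B})\neq0$ and
\[
\dim\widetilde B_k=\dim B_k/N_k+\dim N_{k-1}\quad\text{for all }k.
\]
\end{lemma}

\begin{proof}
Put $\widetilde F^k=F^k\oplus N_{k-1}$, so that $F^k\subseteq\widetilde F^k\subseteq F^{k-1}$. Every $y\in x+E^1_F$ preserves $\widetilde F$. For $z\in E^2_{\widetilde F}$ we have
\begin{equation}\label{inclusions}
zF^k\subseteq\widetilde F^{k+2}=F^{k+2}\oplus N_{k+1},\qquad zN_k\subseteq\widetilde F^{k+3}\subseteq F^{k+2}.
\end{equation}
So $z\in E_F^1$, and its degree one part maps $B$ into $N$ and kills $N$. Since $\xi$ preserves $N$, it follows that $\tr\xi z=0$.

The sum \eqref{coeff} therefore breaks up into sums over cosets of $E^2_{\widetilde F}$, on each of which the character is constant. So there is $y\in x+E_F^1$ with $\sum_{z\in E^2_{\widetilde F}}f(y+z)\neq0$. The function
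\[
z'\longmapsto\sum_{z\in E^2_{\widetilde F}}f(y+z'+z)
\]
on $E^1_{\widetilde F}/E^2_{\widetilde F}$ is then nonzero, so it has a nonzero Fourier coefficient at some linear form $\widetilde\xi$. Such a form is an element of degree $-1$ of $E^*_{\gr_{\widetilde F}B}$. Let $\widetilde B=(\gr_{\widetilde F}B,\gr y,\widetilde\xi)$. By \eqref{coeff}, $(f,\Gamma_{\widetilde B})\neq0$. In particular $\Gamma_{\widetilde B}\neq0$, so $\widetilde B$ is a $\Pi$-module.
\end{proof}

\begin{proposition}\label{complete}
If $f\in\Hsc[\dd]$ is nonzero, there is a minimal $B$ with $(f,\Gamma_B)\neq0$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the set of graded $\Pi$-modules $B$ with $(f,\Gamma_B)\neq0$. It contains a module concentrated in degree $0$. For $B\in\Sigma$, define the integers
\[
w(B)=\sum_{k\geq1}\theta(F^k),\qquad h(B)=\sum_{k\geq1}|\dim F^k|\geq0.
\]
Suppose that $F^k=F^{k+1}=W$ with $\theta(W)>0$. Then $E(B/W,W)\subseteq E_F^2$, so \eqref{coeff} vanishes by \eqref{constant}. Hence, for $B\in\Sigma$, a subspace with $\theta>0$ occurs at most once in $F$. There are at most $|\dd|$ such terms, so $w$ is bounded above on $\Sigma$.

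Choose $B\in\Sigma$ with $w(B)$ maximal and, subject to this, with $h(B)$ minimal. Let $N$ be a graded submodule. Lemma \ref{exchange} gives $\widetilde B\in\Sigma$ with
\[
w(\widetilde B)=w(B)+\theta(N),\qquad h(\widetilde B)=h(B)+|\dim N|.
\]
Hence $\theta(N)\leq0$. Suppose that $\theta(N)=0$ and $N_0=B_0$. Then $\widetilde B_0=0$, so $\widetilde B[-1]\in\Sigma$. This module has the same $w$ as $B$, and its $h$ is $h(B)+|\dim N|-|\dd|$. By the choice of $B$ we get $N=B$. So $B$ is minimal.
\end{proof}

Propositions \ref{orth} and \ref{complete} prove Theorem \ref{thmA}(1).

\subsection{A PBW basis}

\begin{proof}[Proof of Theorem \ref{thmA}(2)]
\emph{Step 1: orthogonality.} Let $u=u'\star y$ and $v=v'\star z$ be two products as in the statement, with last factors $y$ and $z$. We may assume that $\mu(z)\geq\mu(y)$. We have $(u,v)=(\Delta(u),v'\otimes z)$, and $\Delta(u)$ is the product of the coproducts of the factors of $u$.

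In each term of this product, a factor of slope $\lambda$ contributes to the second tensor factor a piece that has dimension zero or slope at most $\lambda$. So $(u,v)\neq0$ forces $\mu(z)=\mu(y)$, and only $y$ can contribute. This gives $\dim z\leq\dim y$, and equality holds by symmetry. The only remaining term is $u'\otimes y$, so $(u,v)=(u',v')(y,z)$. By induction, the products are pairwise orthogonal and nonzero.

\emph{Step 2: spanning.} Let $f\in\HH[\dd]$ be nonzero. Put $\omega(\ee,\ee')=|\ee|\sigma(\ee')-\sigma(\ee)|\ee'|$. This is bilinear and has the sign of $\mu(\ee')-\mu(\ee)$. Consider the decompositions $\dd=\ee^1+\dots+\ee^r$ into nonzero vectors such that $f$ is not orthogonal to $\HH[\ee^1]\star\dots\star\HH[\ee^r]$. Choose one with $\alpha=\sum_{j<j'}\omega(\ee^j,\ee^{j'})$ maximal and, subject to this, with $r$ minimal.

Merging $\ee^j$ and $\ee^{j+1}$ gives another such decomposition and subtracts $\omega(\ee^j,\ee^{j+1})$ from $\alpha$. So the slopes of the $\ee^j$ are strictly increasing. Replacing $\ee^j$ by $(\ee^j-\ee,\ee)$ with $\mu(\ee)>\mu(\ee^j)$ increases $\alpha$, so the resulting space of products is orthogonal to $f$. By \eqref{split}, $f$ is not orthogonal to $\Hsc[\ee^1]\star\dots\star\Hsc[\ee^r]$. By part (1), this space is spanned by products as in the statement.
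\end{proof}

\begin{remark}
Let $I_\ee(q)$ be the number of indecomposable representations of dimension $\ee$. Comparing the Hilbert series given by Theorem \ref{thmA}(2) and by the Krull--Schmidt theorem, we get for each slope $\lambda$
\[
1+\sum_{\mu(\ee)=\lambda}\dim\Hsc[\ee]\,z^{\ee}=\prod_{\mu(\ee)=\lambda}(1-z^{\ee})^{-I_\ee(q)}.
\]
If $\mu$ is generic for $\dd$, then $\dim\Hsc[\dd]$ is the Kac polynomial $A_{Q,\dd}(q)$. Thus $A_{Q,\dd}(q)=|\mathfrak M^{\Gm}(\F_q)|$, which is a form of the point count of Crawley-Boevey and Van den Bergh \cite{CBV}. Theorem \ref{thmA} lifts this identity to a basis, in every characteristic.
\end{remark}

\section{Cuspidal functions of arbitrary quivers}\label{s5}

\subsection{The equations}

\begin{proof}[Proof of Theorem \ref{thmB}]
Cuspidal functions are semicuspidal, and they satisfy the equations by \eqref{product}. Conversely, let $f\in\Hsc[\dd]$ be a function that is not cuspidal. Choose $0<\ee<\dd$ such that $f$ is not orthogonal to $\HH[\dd-\ee]\star\HH[\ee]$, with $\theta(\ee)$ maximal. Since $f$ is semicuspidal, $\mu(\ee)\leq\mu(\dd)\leq\mu(\dd-\ee)$.

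Let $0<\ee'<\ee$ satisfy $\mu(\ee')>\mu(\ee)$. Then
\[
\theta(\ee')>|\dd||\ee'|(\mu(\ee)-\mu(\dd))\geq\theta(\ee),
\]
so $f$ is orthogonal to $\HH[\dd-\ee]\star\HH[\ee-\ee']\star\HH[\ee']$.

Let $0<\mathbf c<\dd-\ee$ satisfy $\mu(\mathbf c)<\mu(\dd-\ee)$. Then
\[
\theta(\mathbf c)<|\dd||\mathbf c|(\mu(\dd-\ee)-\mu(\dd))\leq\theta(\dd-\ee),
\]
that is, $\theta(\dd-\mathbf c)>\theta(\ee)$. So $f$ is orthogonal to $\HH[\mathbf c]\star\HH[\dd-\ee-\mathbf c]\star\HH[\ee]$.

Applying \eqref{split} to both factors, we see that $f$ is not orthogonal to $\Hsc[\dd-\ee]\star\Hsc[\ee]$. By Theorem \ref{thmA}(1) and \eqref{product}, one of the equations fails for $f$.
\end{proof}

\subsection{Some examples}

\subsubsection{Affine quivers}
Let $Q$ be affine and acyclic, let $\sigma=\langle\delta,-\rangle$ be the defect, and let $B$ be minimal of dimension $r\delta$. Let $J_k\subseteq B_k$ be the preinjective part. Since $\Ext^1(B_k/J_k,J_{k+1})=0$, the sum $\bigoplus J_k$ is a graded submodule. Its defect is positive unless it is zero, so it is zero. The total defect vanishes, so all $B_k$ are regular. Then $B_0$ is a submodule with $\theta=0$, whence $B=B_0$.

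So the minimal modules are the regular representations. The equations of Theorem \ref{thmB} with $\mu(B'')=0$ define the regular cuspidal functions of \cite{He}, and the others cut out the hyperplane of \cite[Theorem 1.1]{He}.

\subsubsection{Five points on a line}
Let $Q$ have five sources, each with one arrow to a common sink. Let $\dd$ be $1$ at the sources and $2$ at the sink. This is a hyperbolic dimension vector. Take $\sigma$ equal to $1$ on the sources and $0$ on the sink.

The minimal modules in degree $0$ are the configurations of five points on $\mathbf P^1$ in which no three coincide. They are the $q^2+5q+1$ rational points of the split quintic del Pezzo surface.

There are ten more minimal modules. In each, $B_0$ and $B_1$ are indecomposable with one-dimensional sink, supported on two sources and on the other three respectively, and $\xi\neq0$. Here $\Ext^1(B_0,B_1)$ is a line. If $M$ is the nonsplit extension, then
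\[
\Gamma_B=(q-1)\big((q-1)[B_0\oplus B_1]-[M]\big),\qquad(\Gamma_B,\Gamma_B)=q(q-1).
\]
The total $q^2+5q+11$ is the Kac polynomial. In particular, semistable representations of $Q$ alone do not suffice.

\subsection{There is no natural basis of cuspidal functions}

\begin{proposition}\label{nobasis}
Let $Q$ be the Kronecker quiver and let $q>11$. Let $\SL_2(\F_q)$ act on $\HH$ by linear changes of the two arrows. No basis of the space of cuspidal functions of dimension $(1,1)$ is permuted, even up to scalars, by this group.
\end{proposition}

\begin{proof}
The space consists of the functions on $\mathbf P^1(\F_q)$ with sum zero. It has dimension $q$, and the action on it is nontrivial. For $q>11$, the group $\SL_2(\F_q)$ has no proper subgroup of index at most $q$ (Galois; see \cite[Ch.~XII]{Di}). So it would fix the line of each basis vector. Being perfect, it would then act trivially.
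\end{proof}

\section{Cusp forms over a function field}\label{s6}

\subsection{Notation and Poincar\'e series}\label{s61}
Let $G=\GL_n$. An element $g\in G(\AAA)$ defines a vector bundle $\VV_g$ on $X$ with generic fibre $\KK^n$ and local lattices $g_x\OO_x^n$. Fix $e\in\Z$. Let $\mathcal A_e$ be the space of compactly supported, locally constant functions on $G(\KK)\backslash\{g:\deg\VV_g=e\}$. It carries the $L^2$ scalar product for which $G(\OO)$ has volume $1$. For a coherent sheaf $N$, put $\theta(N)=n\deg N-e\rk N$. For a unipotent group $U$, give $[U]=U(\KK)\backslash U(\AAA)$ volume $1$.

For a subspace $W\subseteq\KK^n$, let $U_W=1+\Hom(\KK^n/W,W)$. We call $f\in\mathcal A_e$ \emph{semicuspidal} if
\[
\int_{[U_W]}f(ug)\,du=0\qquad\text{whenever }\theta(\VV_g\cap W)>0.
\]
It is \emph{cuspidal} if the integral vanishes for all $g$ and all $W\neq0,\KK^n$. By Harder's theorem \cite{Ha}, a cuspidal function of degree $e$ that is invariant under an open subgroup has compact support. So $\Asc$ contains all cusp forms of degree $e$.

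For a filtration $F$ of $\KK^n$, let $\gl^m_F$ be the space of endomorphisms $z$ with $zF^k\subseteq F^{k+m}$ for all $k$. Put $U_F=1+\gl^1_F$ and $U_F^2=1+\gl^2_F$. The characters of the compact abelian group $U_F(\KK)U_F^2(\AAA)\backslash U_F(\AAA)$ are the functions
\[
\psi_\xi(u)=\psi\big(\Res\tr\xi(u-1)\big).
\]
Here $\xi$ is an endomorphism of degree $-1$ of $\gr_F\KK^n$ with coefficients in rational differential forms, and $\Res$ is the sum of the traces to $\F_q$ of the local residues. We put
\[
f_{F,\xi}(g)=\int_{[U_F]}f(ug)\,\overline{\psi_\xi(u)}\,du.
\]

A \emph{graded Higgs bundle} is a bundle $B=\bigoplus_{k\geq0}B_k$ with rational maps $\xi:B_{k+1}\dashrightarrow B_k\otimes\Omega^1_X$. A \emph{subobject} is a graded subsheaf whose generic fibre is stable under $\xi$. In rank $n$ and degree $e$, we define semistable and minimal objects as in Definition \ref{minimal}. It suffices to test saturated subobjects, because passing from a nonsaturated one to its saturation strictly increases $\theta$.

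A triple $(F,\xi,g)$ defines the graded Higgs bundle $(\gr_F\VV_g,\xi)$. By the Iwasawa decomposition, knowing the bundle $\gr_F\VV_g$ inside $\gr_F\KK^n$ is the same as knowing the double coset $U_F(\AAA)gG(\OO)$.

For each isomorphism class of minimal $B$, fix a triple $(F,\xi,b)$ that realizes it, where $F$ is a standard flag with block diagonal Levi subgroup $L$ and $b\in L(\AAA)$. Write $U=U_F$. Then $\Aut B$ is the finite group of those $\gamma\in L(\KK)\cap bL(\OO)b^{-1}$ that fix $\xi$. Put
\[
H_B=(b^{-1}\Aut(B)\,b)\ltimes U(\OO).
\]
Let $\psi_B$ be the character of $H_B$ that is trivial on the first factor and equals $\psi_\xi(bub^{-1})$ at $u\in U(\OO)$. Let $\mathcal I_B=\Ind_{H_B}^{G(\OO)}\psi_B$ be the space of locally constant functions $\varphi$ on $G(\OO)$ with $\varphi(h\kappa)=\psi_B(h)\varphi(\kappa)$ for $h\in H_B$. It carries the $L^2$ scalar product.

For $\varphi\in\mathcal I_B$, define $\widetilde\varphi(ub\kappa)=\psi_\xi(u)\varphi(\kappa)$ on $U(\AAA)bG(\OO)$, and $\widetilde\varphi=0$ elsewhere on $G(\AAA)$. This function is left invariant under $U(\KK)$ and $\Aut B$, and its support is compact modulo $U(\KK)$. The \emph{Poincar\'e series} of $\varphi$ is
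\[
\Gamma_B\varphi(g)=\sum_{\gamma\in U(\KK)\backslash G(\KK)}\widetilde\varphi(\gamma g).
\]
It lies in $\mathcal A_e$, and the map $\Gamma_B$ is $G(\OO)$-equivariant.

For $f\in\mathcal A_e$, the function $f_B(\kappa)=f_{F,\xi}(b\kappa)$ lies in $\mathcal I_B$. Unfolding gives
\begin{equation}\label{adj}
(f,\Gamma_B\varphi)=c_B\,(f_B,\varphi),\qquad c_B=q^{-\sum_{k<l}\chi(X,B_k^\vee\otimes B_l)},
\end{equation}
because $c_B$ is the volume of $U(\KK)\backslash U(\AAA)bG(\OO)$.

\subsection{The decomposition of semicuspidal forms}
The following is the precise form of Theorem \ref{thmC}.

\begin{theorem}\label{curve}
The maps $\Gamma_B$, for $B$ minimal, have pairwise orthogonal images in $\Asc$, and
\[
(\Gamma_B\varphi,\Gamma_B\varphi')=c_B\,|\Aut B|\,(\varphi,\varphi').
\]
Every $f\in\Asc$ is the finite sum $f=\sum_B|\Aut B|^{-1}\,\Gamma_Bf_B$.
\end{theorem}

\begin{proof}
\emph{Step 1: the Fourier coefficients of $\Gamma_B\varphi$.} Let $(F',\xi',g)$ be any triple. Put $U'=U_{F'}$ and $R_\gamma=U'\cap\gamma^{-1}U\gamma$. Unfolding gives
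\begin{equation}\label{unfold}
(\Gamma_B\varphi)_{F',\xi'}(g)=\sum_{\gamma\in U(\KK)\backslash G(\KK)/U'(\KK)}\ \int_{R_\gamma(\KK)\backslash U'(\AAA)}\widetilde\varphi(\gamma ug)\,\overline{\psi_{\xi'}(u)}\,du.
\end{equation}
Suppose that the term of $\gamma$ is nonzero, and put $F''=\gamma^{-1}F$. Then:
\begin{enumerate}
\item[(i)] $\gamma ug\in U(\AAA)bG(\OO)$ for some $u\in U'(\AAA)$;
\item[(ii)] $\psi_\xi(\gamma r\gamma^{-1})=\psi_{\xi'}(r)$ for all $r\in R_\gamma(\AAA)$, as one sees by integrating first over $[R_\gamma]$.
\end{enumerate}
We have $R_\gamma=1+(\gl^1_{F''}\cap\gl^1_{F'})$. So (ii) says that the linear forms defined by $\gamma^{-1}\xi\gamma$ on $\gl^1_{F''}$ and by $\xi'$ on $\gl^1_{F'}$ agree on the intersection. They are therefore restrictions of a single form $z\mapsto\tr\zeta z$, with $\zeta\in\End(\KK^n)\otimes\Omega^1_{\KK}$.

This form kills $\gl^2_{F''}$ and $\gl^2_{F'}$, so $\zeta F''^k\subseteq F''^{k-1}$ and $\zeta F'^k\subseteq F'^{k-1}$. For $\VV=\VV_{ug}$ with $u$ as in (i), we obtain
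\begin{equation}\label{two}
(\gr_{F''}\VV,\gr\zeta)\simeq B,\qquad(\gr_{F'}\VV,\gr\zeta)=(\gr_{F'}\VV_g,\xi').
\end{equation}

\emph{Step 2: $\Gamma_B\varphi$ is semicuspidal.} Take $F'^1=F'^2=W$, $F'^3=0$ and $\xi'=0$. Then \eqref{unfold} is the constant term along $U_W$. If it is nonzero, Step 1 gives a $\zeta$ that preserves $W$. Then $\gr_{F''}(\VV\cap W)$ is a subobject of $B$, so $\theta(\VV_g\cap W)=\theta(\VV\cap W)\leq0$.

\emph{Step 3: orthogonality.} Let $(F',\xi',b')$ be the triple chosen for a minimal $B'$, and take $g=b'\kappa$ with $\kappa\in G(\OO)$. Consider a nonzero term of \eqref{unfold}. Let $N^m_k$ be the image of $\VV\cap F''^k\cap F'^{k+m}$ in $\gr^k_{F''}\VV$, and define $N'^m$ symmetrically. By \eqref{two}, these are subobjects of $B$ and $B'$.

Let $A_{k,l}$ be the bigraded pieces of $\VV$ for $F''$ and $F'$. They are coherent sheaves, possibly with torsion. The sheaf $N^0$ is filtered by the $A_{k,l}$ with $l\geq k$, and $N'^1$ is filtered by those with $l<k$. Hence $\theta(N^0)+\theta(N'^1)=0$. As in Proposition \ref{orth}, we deduce $N^0=B$. So $F''^k\subseteq F'^k+F''^{k+1}$ for all $k$, and $F''^k\subseteq F'^k$ by descending induction. By symmetry, $F''=F'$.

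Now \eqref{two} shows that $B\simeq B'$, so the two chosen triples coincide. Then $\gamma$ stabilizes $F$, and its double coset has a unique representative in $L(\KK)$. Conditions (i) and (ii) say that this representative lies in $\Aut B$. Each element of $\Aut B$ contributes $\varphi(\kappa)$. We have proved that
\begin{equation}\label{delta}
(\Gamma_B\varphi)_B=|\Aut B|\,\varphi,\qquad(\Gamma_B\varphi)_{B'}=0\quad\text{if }B'\not\simeq B.
\end{equation}
Together with \eqref{adj}, this gives the orthogonality and the scalar products.

\emph{Step 4: if $f\in\Asc$ is nonzero, then some $f_B$ is nonzero.} Let $\Sigma$ be the set of triples $(F,\xi,g)$ with $f_{F,\xi}(g)\neq0$. It contains triples with trivial filtration. Put
\[
w=\sum_{k\geq1}\theta(\VV_g\cap F^k),\qquad h=\sum_{k\geq1}\dim F^k.
\]
Replacing $g$ by $ug$ with $u\in U_F(\AAA)$ changes neither $w$ nor membership in $\Sigma$, so we may assume $f(g)\neq0$. Only finitely many bundles occur in the support of $f$, so the terms of $w$ are bounded above. If $F^k=F^{k+1}=W$, then $U_W$ is a normal subgroup of $U_F$ contained in $U_F^2$, and $f_{F,\xi}(g)$ is an average of constant terms along $U_W$. Hence a term with $\theta>0$ occurs at most once in $F$, and $w$ is bounded above on $\Sigma$.

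Let $(F,\xi,g)\in\Sigma$, and let $N$ be a saturated subobject of $(\gr_F\VV_g,\xi)$. Let $\widetilde F^k\subseteq F^{k-1}$ be the preimage of the generic fibre of $N_{k-1}$. The group $U_F$ stabilizes $\widetilde F$. The computation \eqref{inclusions} shows that $U^2_{\widetilde F}$ is contained in $U_F$ and that $\psi_\xi$ is trivial on it. It is normal in $U_F$, so there is $u\in U_F(\AAA)$ with
\[
\int_{[U^2_{\widetilde F}]}f(vug)\,dv\neq0.
\]
Fourier expansion along $U_{\widetilde F}/U^2_{\widetilde F}$ then gives $\widetilde\xi$ with $(\widetilde F,\widetilde\xi,ug)\in\Sigma$. Since $\gr_F\VV_{ug}=\gr_F\VV_g$, this triple has invariants $w+\theta(N)$ and $h+\rk N$.

If $N_0$ is the whole degree $0$ part, then $\widetilde F^1=\KK^n$. We may then shift $\widetilde F$ down by one, which keeps $w$ and lowers $h$ by $n$. As in Proposition \ref{complete}, a triple with $w$ maximal and then $h$ minimal therefore defines a minimal $B$. Up to the action of $G(\KK)$, it has the form $(F,\xi,ub\kappa)$, where $(F,\xi,b)$ is the triple chosen for $B$. So $f_B\neq0$.

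\emph{Step 5: only finitely many $f_B$ are nonzero.} Let $B$ be minimal, $k\geq1$ and $F^k\neq0$. The sum $\bigoplus_{l<k}B_l$ is a proper subobject containing $B_0$, so $\theta(\bigoplus_{l\geq k}B_l)>0$. Moreover $B_k\neq0$, since otherwise $\bigoplus_{l\geq k}B_l$ would be a subobject.

So if $f_B\neq0$, the graded bundle underlying $B$ comes from a strictly decreasing chain of subbundles with $\theta>0$ in a bundle of the support of $f$. There are finitely many such chains. If $f$ is invariant under the principal congruence subgroup of level $D$, then $\psi_B$ is trivial on its intersection with $U(\OO)$. So the poles of $\xi$ are bounded by $D$, which leaves finitely many $\xi$.

Finally, $f-\sum_B|\Aut B|^{-1}\Gamma_Bf_B$ lies in $\Asc$, and all its coefficients vanish by \eqref{delta}. It is zero by Step 4.
\end{proof}

\subsection{Consequences}

\subsubsection{Ramification that excludes Eisenstein series}
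For $0<r<n$, let $J_r\subseteq G(\OO)$ be the group of matrices $\left(\begin{smallmatrix}t1_r&*\\0&1_{n-r}\end{smallmatrix}\right)$ with $t\in\F_q^\times$. Call a smooth representation of $G(\OO)$ \emph{non-Eisenstein} if it has no nonzero vector fixed by any of the groups $J_r$. An example is a cuspidal representation of the finite group $\GL_n(\OO_x/\mathfrak m_x)$ at one place $x$, tensored with arbitrary representations, of any depth, at the other places.

\begin{cor}\label{types}
Let $\tau$ be an irreducible non-Eisenstein representation of $G(\OO)$. The $\tau$-isotypic part of the space of cusp forms of degree $e$ is the orthogonal direct sum of the spaces $\Gamma_B(\mathcal I_B[\tau])$, for $B$ minimal. In particular, $\tau$ occurs in it with multiplicity $\sum_B\dim\Hom_{H_B}(\tau,\psi_B)$.
\end{cor}

\begin{proof}
Let $W=\KK^r$, and let $l$ be an ad\`elic point of the Levi subgroup $\GL_r\times\GL_{n-r}$. The linear form $f\mapsto\int_{[U_W]}f(ul)\,du$ on $\mathcal A_e$ is $J_r$-invariant, because $\mathrm{diag}(t1_r,1_{n-r})$ is rational and commutes with $l$. So this form vanishes on $\mathcal A_e[\tau]$. By the Iwasawa decomposition, all functions in $\mathcal A_e[\tau]$ are cuspidal. Hence $\Asc[\tau]$ is the $\tau$-isotypic part of the space of cusp forms. Now apply Theorem \ref{curve} and Frobenius reciprocity.
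\end{proof}

\subsubsection{Generic tame ramification}
Let $S\subseteq X(\F_q)$, and let $\chi_{x,j}$, for $x\in S$ and $1\leq j\leq n$, be characters of $\F_q^\times$ whose product is trivial. Assume that they are \emph{generic}: $\prod_{x\in S}\prod_{j\in T_x}\chi_{x,j}\neq1$ whenever the sets $T_x\subseteq\{1,\dots,n\}$ all have the same cardinality $r$, with $0<r<n$. Let $I_S\subseteq G(\OO)$ be the subgroup of matrices that are upper triangular modulo every $x\in S$. The $\chi_{x,j}$ define a character $\chi$ of $I_S$ through the diagonal entries.

\begin{cor}\label{tame}
Assume that $\gcd(n,e)=1$. The space of cusp forms of degree $e$ that transform under $I_S$ by $\chi$ has an orthogonal basis of Poincar\'e series, canonical up to scalars. It is indexed by the isomorphism classes of the following data:
\begin{enumerate}
\item a stable graded Higgs bundle $B$ of rank $n$ and degree $e$, with $B_0\neq0$, whose field $\xi$ has at most simple poles, all in $S$;
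\item for each $x\in S$, a complete flag of graded subspaces in the fibre of $B$ at $x$, such that the residue of $\xi$ maps each step into the next smaller one.
\end{enumerate}
\end{cor}

These data are the $\F_q$-points of the $\Gm$-fixed locus in the moduli space of stable strongly parabolic Higgs bundles with small weights, as in Remark \ref{generic}.

\begin{proof}
By the Bruhat decomposition, $\mathrm{diag}(t1_r,1_{n-r})$ acts on the $U_{\KK^r}(\OO)$-invariants of $\Ind_{I_S}^{G(\OO)}\chi$ through the characters $\prod_x\prod_{j\in T_x}\chi_{x,j}$ with $|T_x|=r$. So this representation is non-Eisenstein. By Corollary \ref{types}, our space is the orthogonal sum of the images of the $(I_S,\chi)$-eigenspaces of the $\mathcal I_B$. Since $\gcd(n,e)=1$, minimal means stable with $B_0\neq0$, and $\Aut B=\F_q^\times$.

The eigenspace in $\mathcal I_B$ has an orthogonal basis of functions supported on single double cosets $H_B\kappa I_S$. The double cosets that occur are those for which $\psi_B$ agrees with the conjugate of $\chi$ on $H_B\cap\kappa I_S\kappa^{-1}$. The set $G(\OO)/I_S$ parametrizes families of complete flags in the fibres of $B$ at the points of $S$, and each $H_B$-orbit contains exactly one family of graded flags.

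Both characters are trivial on the scalars, and the conjugate of $\chi$ is trivial on the pro-$p$ group $U(\OO)\cap\kappa I_S\kappa^{-1}$, where $p$ is the characteristic. So the condition is that $\psi_B$ be trivial on this last group. This means that $\xi$ has at most simple poles, all in $S$, and that each residue is orthogonal to the endomorphisms of degree $1$ that preserve the flag. The flag is graded and the residue has degree $-1$, so the residue is then orthogonal to all endomorphisms that preserve the flag. That is condition (2).
\end{proof}

\end{document}
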